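\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\cbar}{\widehat{\mathbb C}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\pinf}{\partial_\infty}
\newcommand{\id}{\mathrm{id}}

\title[A quasi-isometric ending lamination theorem]{A quasi-isometric ending lamination theorem and quasisymmetric rigidity of Kleinian limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the quasisymmetric maps between limit sets of arbitrary finitely generated Kleinian groups. Circles and the sphere aside, they are exactly the boundary maps of the quasi-isometries that preserve parabolic subgroups and ending laminations. Each of them is virtually equivariant on every degenerate end, so the limit set, as a metric space, determines the ending laminations up to commensurability. We deduce the quasisymmetric classification of singly degenerate limit sets and a topological characterization of the quasisymmetrically rigid Kleinian groups.
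\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks how much of a Kleinian group can be recovered from the metric geometry of its limit set. The natural equivalence is quasisymmetry. A homeomorphism $f$ between metric spaces is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$,
\[
|x-y|\le t\,|x-z|\quad\Longrightarrow\quad |f(x)-f(y)|\le \eta(t)\,|f(x)-f(z)|.
\]

Ha\"issinsky and Luo \cite{HL26} study this question for geometrically finite groups. They contrast a rigid regime, where the limit set determines the group up to commensurability, as Schottky sets do \cite{BKM09}, with a universal regime, where it retains only its topology, as circles do. In their account, universality fails because of embedded carpets or rank-two cut points.

The remaining finitely generated groups have degenerate ends. They are classified by the ending lamination theorem \cite{Min10,BCM12}, and their ending laminations can be read from the action of the group on the limit set \cite{Mj14b}. The question we pursue is what survives when the action is forgotten:

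\smallskip
\noindent\emph{Does the limit set alone, as a metric space, remember the ending laminations?}
\smallskip

We show that it does, unless it is the whole sphere. This is part of a description of all quasisymmetries between limit sets, valid for every finitely generated Kleinian group. It also reveals a source of rigidity unrelated to carpets: singly degenerate limit sets are dendrites, and they lie in the rigid regime.

\subsection{Quasisymmetries and end invariants}
Kleinian groups are assumed to be finitely generated and non-elementary. They are also assumed to be torsion-free, which by Selberg's lemma does not restrict the class of limit sets. We write $\La(G)$ for the limit set and $\Omega(G)$ for its complement. Quasiconformal and M\"obius maps may reverse orientation. Objects attached to a second group $G'$ carry primes.

The convex core of $G$ is the union of a compact core $K$, of cusps, and of neighborhoods of the degenerate ends (see \S\,\ref{ss:core}). The core meets the cusps in a union $P$ of annuli and tori. It meets the degenerate ends in compact surfaces $S_1,\dots,S_k$, each carrying an ending lamination. The group is geometrically finite when $k=0$.

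Let $Y\subset\Hyp^3$ be the universal cover of $K$. With its path metric, it is quasi-isometric to $G$. The components of the preimage of $P$ are the \emph{parabolic faces} of $Y$, and those of the preimages of the $S_i$ are the \emph{degenerate faces}. We write $H_T<G$ for the stabilizer of a degenerate face $T$. The face $T$ is simply connected unless the end is compressible, and its universal cover $\wt T$ carries the lifted ending lamination. A quasi-isometry \emph{matches} two such laminations if its boundary map induces a bijection between the pairs of endpoints of their leaves.

\begin{defn}\label{def:pres}
A quasi-isometry $\varphi:Y\to Y'$ \emph{preserves the end invariants} if there are a constant $A$ and bijections $\Pi\mapsto \Pi'$ between the parabolic faces and $T\mapsto T'$ between the degenerate faces such that:
\begin{enumerate}
\item[(E1)] $\varphi(\Pi)$ is within Hausdorff distance $A$ of $\Pi'$;
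\item[(E2)] $\varphi|_T$ is within distance $A$ of a homotopy equivalence $T\to T'$ whose lift $\wt T\to\wt T'$ is an $A$-quasi-isometry matching the ending laminations.
\end{enumerate}
\end{defn}

\begin{thmx}[Quasi-isometric ending lamination theorem]\label{thm:A}
Let $G$ and $G'$ be finitely generated Kleinian groups.
\begin{enumerate}
\item Every quasi-isometry $Y\to Y'$ that preserves the end invariants extends continuously to a quasisymmetric homeomorphism $\La(G)\to\La(G')$.
\item If $\La(G)$ is neither a Jordan curve nor $\cbar$, then every quasisymmetric homeomorphism $\La(G)\to\La(G')$ arises in this way, from a quasi-isometry that is unique up to bounded distance.
\end{enumerate}
\end{thmx}

For convex cocompact groups this is Paulin's theorem \cite{Pau96}. For geometrically finite groups, (1) is contained in \cite[Theorem 3.18]{HLe}, and the invariance of parabolic points is \cite[Theorem 4.1]{HL26}. When the quasi-isometry comes from an isomorphism, (1) reduces to Tukia's theorem \cite{Tuk85} and the ending lamination theorem. The exceptions in (2) are needed, since the circle and the sphere are limit sets both of groups with cusps and of groups without.

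\subsection{Ending laminations as quasisymmetry invariants}
Two ending laminations $\la\subset S$ and $\la'\subset S'$ are \emph{commensurable} if some homeomorphism between finite covers of $S$ and $S'$ carries the preimage of $\la$ to that of $\la'$.

\begin{thmx}\label{thm:B}
Let $f:\La(G)\to\La(G')$ be quasisymmetric, where $\La(G)$ is neither a Jordan curve nor $\cbar$. There is a bijection $T\mapsto T'$ between the degenerate faces such that:
\begin{enumerate}
\item the ending laminations of $T$ and $T'$ are commensurable;
\item $f$ conjugates the action of a finite index subgroup of $H_T$ on $\La(H_T)$ to the action of a finite index subgroup of $H_{T'}$ on $\La(H_{T'})$.
\end{enumerate}
\end{thmx}

A Kleinian surface group is \emph{singly degenerate} if it has no accidental parabolics and exactly one of its two ends is degenerate. For these groups the classification is complete.

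\begin{cor}\label{cor:single}
Let $G$ be singly degenerate and let $G'$ be any finitely generated Kleinian group. Then $\La(G)$ and $\La(G')$ are quasisymmetric if and only if $G'$ is singly degenerate and the two ending laminations are commensurable. Every quasisymmetry between them extends to a quasiconformal map of $\cbar$ that conjugates finite index subgroups of $G$ and $G'$.
\end{cor}

\begin{cor}\label{cor:dendrite}
For every closed orientable surface $S$ of genus at least two, there are continuum many singly degenerate groups isomorphic to $\pi_1(S)$ whose limit sets are all homeomorphic to one dendrite and are pairwise not quasisymmetric.
\end{cor}

\subsection{Quasisymmetric rigidity}
A homeomorphism $\La(G)\to\La(G')$ is \emph{virtually equivariant} if it conjugates finite index subgroups of $G$ and $G'$. Let $R$ be the closure of $\partial K\setminus(P\cup S_1\cup\dots\cup S_k)$, the part of $\partial K$ facing the conformal boundary. We call $G$ \emph{relatively acylindrical} if $R$ is incompressible and every incompressible annulus in $K$ with boundary in $R\cup P$ is homotopic, relative to its boundary, into $\partial K$. No condition is placed on disks or annuli that end on a degenerate surface.

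\begin{thmx}\label{thm:C}
Let $G$ be a finitely generated Kleinian group whose limit set is neither a Jordan curve nor $\cbar$. The following are equivalent.
\begin{enumerate}
\item $G$ is relatively acylindrical.
\item Every quasisymmetry from $\La(G)$ onto the limit set of a finitely generated Kleinian group is virtually equivariant.
\item Every quasisymmetry of $\La(G)$ onto itself is virtually equivariant.
\end{enumerate}
\end{thmx}

In the geometrically finite case, rigidity comes from deforming the limit set to a Schottky set and applying \cite{BKM09}; see \cite{HLe}. We will see that this method reaches all relatively acylindrical groups except the singly degenerate ones, which are covered by Corollary~\ref{cor:single}. For groups that are not relatively acylindrical, Theorem~\ref{thm:A} turns the classification into a problem about quasi-isometries, but we do not give a list of invariants for that problem.

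\subsection{Rigidity of a single lamination}
These results rest on a theorem about surfaces. By an \emph{ending lamination} on a compact orientable hyperbolic surface with geodesic boundary, we mean a minimal geodesic lamination in the interior that crosses every non-peripheral closed geodesic.

\begin{thmx}\label{thm:D}
Let $\la\subset S$ and $\la'\subset S'$ be ending laminations. Every quasi-isometry $\wt S\to\wt S'$ that matches $\wt\la$ and $\wt\la'$ is at bounded distance from the lift of a homeomorphism between finite covers of $S$ and $S'$. For each $A$, the boundary maps of such $A$-quasi-isometries form finitely many orbits under post-composition with $\pi_1(S')$.
\end{thmx}

The closest earlier result is due to Farb and Mosher \cite{FM02}, see also \cite{Mos03}. They prove rigidity for fiber-respecting quasi-isometries of the singular solv space of a pseudo-Anosov map, and these respect both of its laminations. Theorem~\ref{thm:D} uses only one lamination, and assumes neither periodicity nor bounded geometry.

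\subsection{Outline of the proofs}
Section~\ref{sec:prelim} states the results we import from the classification of Kleinian groups and proves a gluing lemma.

Theorem~\ref{thm:D} is proved in \S\,\ref{sec:lam}. The endpoints of the leaves that cross a compact set form a very sparse subset of the circle: each small piece consists of two much smaller clusters. This is a uniform version of the sparseness found by Birman and Series \cite{BS85}. A quasisymmetry must respect the clusters, so if it fixes two nearby points it fixes everything close to them. This property spreads through the whole lamination.

In \S\,\ref{sec:only} we extend a quasisymmetry of limit sets to the convex hulls. Weak tangents show that the extension preserves $Y$, and Cannon--Thurston maps show that it preserves the faces and their laminations. In \S\,\ref{sec:if} we go in the other direction: Theorem~\ref{thm:D} makes a quasi-isometry virtually equivariant on each degenerate face, and the ending lamination theorem then extends it over the end. The applications are derived in \S\,\ref{sec:app}. The classification theorems of \cite{HL26} are not used.

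\section{Convex hulls, ends and laminations}\label{sec:prelim}

\subsection{Convex hulls}\label{ss:hull}
Let $C=C(G)$ be the convex hull of $\La=\La(G)$ in $\Hyp^3$. The set $\La$ is uniformly perfect \cite{Pom84}. Hence the quasisymmetries $\La\to\La'$ are exactly the boundary maps of the quasi-isometries $C\to C'$ \cite{Pau96,BS00}. Two $A$-quasi-isometries $C\to C'$ with the same boundary map are at a distance bounded in terms of $A$ and the two spaces. The same facts hold for universal covers of compact hyperbolic surfaces with geodesic boundary.

Subspaces and covering spaces carry their path metrics. An inclusion is \emph{uniformly proper} if the intrinsic distance is bounded by a function of the ambient distance. This holds whenever a discrete group of isometries acts cocompactly on the subspace.

\subsection{Decomposition of the convex core}\label{ss:core}
We use the tameness theorem \cite{Ago04,CG06}, Canary's description of the ends \cite{Can93}, and Ahlfors' finiteness theorem. For small enough cusp neighborhoods they give
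\[
C/G=K\cup E_1\cup\dots\cup E_k\cup V_1\cup\dots\cup V_m,
\]
where the pieces have the following properties.
\begin{itemize}
\item $K$ is compact, and its inclusion is a homotopy equivalence.
\item $V_j$ is the part of $C/G$ in the $j$-th cusp. The intersection $K\cap V_j$ is a component of $P$.
\item $E_i\cong S_i\times[0,\infty)$ is a neighborhood of a degenerate end in the complement of the cusps. It meets $K$ in $S_i\times\{0\}$ and the cusps in $\partial S_i\times[0,\infty)$.
\item The frontier of $C/G$ lies in $K$ and the rank-one cusps.
\end{itemize}
If $\La$ lies in a round circle, then $k=0$ and these sets are two-dimensional. This does not affect \S\,\ref{sec:only} or \S\,\ref{sec:if}.

Along each degenerate face $T$ is attached a lift $U_T$ of some $E_i$. It meets the cusps in one \emph{half-plane} over each boundary line of $T$. In suitable upper half-space coordinates, a lift of $V_j$ is a \emph{cone} $B\times[1,\infty)$. Its \emph{base} $B\subset\R^2$ is a strip, a half-plane or the plane, and is the union of a parabolic face and at most two of the half-planes just mentioned.

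A \emph{deep component} is a component $D$ of the closure of $C\setminus Y$. The surface $\Sigma_D=D\cap Y$ is a union of faces. It covers a component $\Sigma$ of $P\cup S_1\cup\dots\cup S_k$, and the quotient of $D$ by its stabilizer is homeomorphic to $\Sigma\times[0,\infty)$.

If $D$ is not a single cone, then $\Sigma$ consists of some of the $S_i$ and the annuli of $P$ adjacent to them. We collapse these annuli to curves and choose a hyperbolic metric in which the curves are geodesic. Then $\Sigma$ becomes a \emph{decorated surface}: a compact hyperbolic surface with a family of disjoint simple closed geodesics, which includes the boundary, and with an ending lamination on each complementary piece. The lifts of these closed geodesics to $\wt\Sigma$ are called \emph{axes}.

\subsection{Ending laminations}
Let $\la$ be an ending lamination on $S$. We view $\wt S$ as a convex subset of $\Hyp^2$, with ideal boundary $\pinf\wt S\subset\mathbb S^1$. A \emph{gap} is a component of $\wt S\setminus\wt\la$. The following facts are standard; see \cite[Chapter 4]{CB88}.
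\begin{enumerate}
\item[(L1)] The lamination $\wt\la$ has empty interior and no isolated leaf. Each gap is a finite ideal polygon or a \emph{crown}. A crown is bounded by a boundary line of $\wt S$ and a bi-infinite chain of leaves, in which consecutive leaves share an endpoint; the chain converges to the two endpoints of the line. There are finitely many $\pi_1(S)$-orbits of leaves that are sides of gaps.
\item[(L2)] At most two leaves end at a given point. If two do, they are consecutive sides of a gap, and we call the point a \emph{spike}.
\end{enumerate}

\subsection{The classification of Kleinian groups}

\begin{theorem}[Ending lamination theorem]\label{thm:elt}\leavevmode
\begin{enumerate}
\item Let $(K,P)\to(K',P')$ be a homeomorphism that matches the degenerate ends and their ending laminations. Then the induced isomorphism $G\to G'$ is realized by a quasiconformal conjugacy of $\cbar$, which is M\"obius if $\La(G)=\cbar$.
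\item Let $E\cong S\times[0,\infty)$ and $E'\cong S'\times[0,\infty)$ be neighborhoods of degenerate ends of two hyperbolic $3$-manifolds. Let $\psi:S\to S'$ be a homeomorphism carrying one ending lamination to the other. Then smaller neighborhoods of the two ends are bi-Lipschitz homeomorphic in the homotopy class of $\psi$.
\end{enumerate}
\end{theorem}

Part (2) is the bi-Lipschitz model theorem, read one end at a time. For incompressible ends the theorem is due to Minsky and Brock--Canary--Minsky \cite{Min10,BCM12}. The compressible case is outlined in \cite{BCM12} and in the appendix of \cite{Mj17}, and the general case is written out in Bowditch's manuscript \cite{Bow}. We need the compressible case only for groups that have a compressible degenerate end.

We use (2) as follows. Lift the bi-Lipschitz map and compose with retractions onto the smaller neighborhoods. This gives a $\psi_*$-equivariant quasi-isometry $\wt E\to\wt E'$, with an equivariant coarse inverse, that sends half-planes to within bounded Hausdorff distance of half-planes.

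\begin{theorem}[Realization \cite{NS12,Ohs11}]\label{thm:real}
Let $(K,P)$ be a pared manifold. Assign to each component of $\partial K\setminus P$ a conformal structure or an ending lamination. Assume that laminations on compressible components lie in the Masur domain and that, if $(K,P)$ is an $I$-bundle, some component receives a conformal structure. Then there is a Kleinian group with core $(K,P)$ and these end invariants.
\end{theorem}

The Masur domain condition depends only on which curves of the surface bound disks in $K$. It holds for the ending laminations of every Kleinian group \cite{Can93}.

Given a decorated surface $\Sigma$, Theorem~\ref{thm:real} provides a \emph{model group} $Q\cong\pi_1(\Sigma)$ with core $\Sigma\times[0,1]$. Its parabolic curves and ending laminations on the top are given by the decoration. Its bottom is a single geometrically finite end.

\begin{theorem}[Cannon--Thurston map \cite{Mj14a,Mj14b,DM16,Mj17}]\label{thm:ct}
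An equivariant map $\wt\Sigma\to C(Q)$ extends continuously to a surjection $c:\pinf\wt\Sigma\to\La(Q)$. The fibers of $c$ with more than one point are:
\begin{enumerate}
\item[(i)] the two endpoints of a leaf that is not a side of a gap;
\item[(ii)] the vertices of a finite gap;
\item[(iii)] the two endpoints of an axis, together with the vertices of the one or two crowns adjacent to it.
\end{enumerate}
\end{theorem}

The references work with the boundary relative to the parabolic subgroups. We have precomposed with the map that identifies the two endpoints of each axis \cite{Flo80}.

\subsection{A gluing lemma}
Let $X$ be either a convex hull $C$ or the universal cover $\wt D$ of a deep component. Let $Y_X$ be $Y$ or $\wt\Sigma$ accordingly. In both cases $X$ is the union of $Y_X$, of a space $U_T$ covering some $E_i$ for each degenerate face $T$ of $Y_X$, and of a cone for each parabolic face. The extension over cones below is standard; compare \cite{Sch95}.

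\begin{lem}\label{lem:glue}
Let $X,X'$ be two such spaces. Let $\varphi:Y_X\to Y_{X'}$ be a quasi-isometry that matches the faces of each type bijectively, within uniformly bounded Hausdorff distance. Suppose we are given uniform quasi-isometries $\Psi_T:U_T\to U_{T'}$ that are uniformly close to $\varphi$ on $T$ and match the half-planes within uniformly bounded Hausdorff distance. Then $\varphi$ extends to a quasi-isometry $X\to X'$.
\end{lem}

\begin{proof}
Let $X_0=Y_X\cup\bigcup_TU_T$. Define $F:X_0\to X_0'$ to be $\varphi$ on $Y_X$ and $\Psi_T$ on $U_T\setminus T$. A path of length at most $1$ in $X_0$ either lies in one $U_T$ or stays within distance $1$ of $Y_X$. In the second case, $F$ is uniformly close along the path to $\varphi$ composed with a nearest point map. Since $Y_X$ is uniformly proper in $X_0$, the map $F$ is coarsely Lipschitz.

Let $B$ be a base, containing the parabolic face $\Pi$. Consider a half-plane of $B$, lying over a line $b\subset\Pi$. It is sent near a half-plane over a line $b'$ that is close to $\varphi(b)$, hence close to $\Pi'$. Distinct parabolic faces have no unbounded set within bounded distance of both, so $b'\subset\Pi'$. Thus $F|_B$ is uniformly close to a map $\psi:B\to B'$, where $B'$ is the base containing $\Pi'$. As $B$ is convex and $B'$ is uniformly proper, $\psi$ is uniformly coarsely Lipschitz for the Euclidean metrics.

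Set $F(z,t)=(\psi(z),t)$ for $z\in B$ and $t>1$. Two points $(z_1,t_1)$ and $(z_2,t_2)$ at distance at most $1$ have comparable heights and satisfy $|z_1-z_2|=O(t_1)$. Hence their images are at bounded distance. A path of length at most $1$ in $X$ that does not lie in one cone stays within distance $1$ of $X_0$, and pushing it vertically into $X_0$ multiplies its length by a bounded factor. So $F:X\to X'$ is coarsely Lipschitz.

Coarse inverses of $\varphi$ and of the $\Psi_T$ give a coarsely Lipschitz map $X'\to X$ in the same way. On each piece, the two compositions move points a uniformly bounded distance.
\end{proof}

\section{Quasisymmetric maps preserving a lamination}\label{sec:lam}

In this section we prove Theorem~\ref{thm:D}. Write $\Gamma=\pi_1(S)$ and $L=\pinf\wt S$. Fix base points $o\in\wt S$ and $o'\in\wt S'$, and measure distances in $L$ by the angle seen from $o$.

An \emph{$A$-map} is the boundary map of an $A$-quasi-isometry that matches the laminations. It is \emph{based} if the quasi-isometry sends $o$ within distance $A$ of $o'$. Based $A$-maps and their inverses are equicontinuous and $\eta$-quasisymmetric, with $\eta$ depending only on $A$ and the surfaces. By the Morse lemma, for each compact set $N$ there is a compact set $N'$ such that all of them send leaves meeting $N$ to leaves meeting $N'$.

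\begin{lem}\label{lem:order}
A homeomorphism $\pinf\wt S\to\pinf\wt S'$ that matches the pairs of endpoints of boundary lines preserves or reverses the cyclic order. Every $A$-map has this property.
\end{lem}

\begin{proof}
Identifying the two endpoints of each boundary line turns $L$ into a circle, and the map descends to a homeomorphism of circles. The order within each pair is then determined by continuity, since its two points are approached from opposite sides. By (L1) and (L2), the endpoints of boundary lines are exactly the pairs of limit points of bi-infinite chains of distinct leaves. So $A$-maps match them.
\end{proof}

\subsection{Sparse sets of endpoints}
For a compact set $N\subset\wt S$, let $Z(N)\subset L$ be the set of endpoints of the leaves that meet $N$. It is compact.

\begin{lem}[Sparseness]\label{lem:sparse}
For every $\delta>0$ there is $r>0$ with the following property. If three points of $Z(N)$ form a set of diameter $s\le r$, then two of them are at distance at most $\delta s$.
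\end{lem}

\begin{proof}
Otherwise there are triples $a_n^1,a_n^2,a_n^3$ in $Z(N)$ whose mutual distances are comparable and tend to $0$. Let $z_n\in\wt S$ be the center of the ideal triangle they span. Then $d(o,z_n)\to\infty$, and $z_n$ is at bounded distance from each ray $[o,a_n^i)$. Let $\ell_n^i$ be a leaf that meets $N$ and ends at $a_n^i$. It passes at bounded distance from both $o$ and $z_n$.

Choose $\gamma_n\in\Gamma$ so that $\gamma_nz_n$ stays bounded. Along a subsequence, the points $\gamma_na_n^i$ converge to three distinct points $a^i$, and $\gamma_no$ converges to some $\xi\in L$. The leaves $\gamma_n\ell_n^i$ meet a fixed compact set, so they converge to leaves joining $\xi$ to $a^i$. Thus three leaves end at $\xi$, contrary to (L2).
\end{proof}

For each endpoint $\xi$ of a leaf, fix a compact set $N_\xi$ whose interior meets every leaf ending at $\xi$, and put $Z_\xi=Z(N_\xi)$.

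\begin{lem}\label{lem:germ}
For every compact set $N'\supset N_\xi$, the sets $Z(N')$ and $Z_\xi$ coincide near $\xi$.
\end{lem}

\begin{proof}
Consider a sequence of leaves that meet $N'$ and have an endpoint tending to $\xi$. A subsequence converges to a leaf ending at $\xi$, so it eventually meets $N_\xi$.
\end{proof}

\begin{lem}[Two fixed points]\label{lem:two}
Given $A$ and an endpoint $\xi$ of a leaf, there is $r>0$ with the following property. Let $h:L\to L$ be an order-preserving based $A$-map that fixes $\xi$ and a point $x\in Z_\xi$ with $0<|x-\xi|<r$. Then $h$ is the identity on
\[
I=\{y\in Z_\xi:\ |y-\xi|\le 2|x-\xi|\}.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:germ} and equicontinuity, $h^{\pm1}$ maps a neighborhood of $\xi$ in $Z_\xi$ into $Z_\xi$. This neighborhood depends only on $A$ and $\xi$. Put $m=\max\{2,\eta(2)\}$, and choose $\delta<1/(m+1)$ with $\eta(\delta)<1/2$. Take $r$ so small that $I$ lies in the neighborhood above, and that Lemma~\ref{lem:sparse} applies with this $\delta$ to triples in $Z_\xi$ of diameter at most $2mr$.

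Let $s=|x-\xi|$. No point $y\in Z_\xi$ satisfies $2s<|y-\xi|\le ms$. Indeed, the triple $\xi,x,y$ would have mutual distances at least $s$ and diameter at most $(m+1)s$. On the other hand, quasisymmetry gives $|h^{\pm1}(y)-\xi|\le\eta(2)s$ for $y\in I$. Hence $h(I)=I$.

Now let $J\subset I$ be a compact set with at least two points such that $h(J)=J$. Since $h$ preserves the order, it fixes the two extreme points $a,b$ of $J$. By Lemma~\ref{lem:sparse}, $J=J_a\sqcup J_b$, where $J_a$ and $J_b$ consist of the points within $\delta|a-b|$ of $a$ and of $b$. For $y\in J_a$ we have
\[
|h(y)-a|\le\eta(\delta)\,|b-a|<\tfrac12|b-a|,
\]
so $h(y)\in J_a$. The same holds for $J_b$, and therefore $h(J_a)=J_a$ and $h(J_b)=J_b$. Both sets have diameter at most $\delta\operatorname{diam}J$. By induction, every point of $I$ lies in invariant sets of arbitrarily small diameter, so it is fixed.
\end{proof}

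\subsection{Unique continuation}

\begin{lem}\label{lem:cont}
Let $h:L\to L$ be an order-preserving $A$-map. If $h$ is the identity on a neighborhood of $\xi$ in $Z_\xi$ for one endpoint $\xi$ of a leaf, then $h=\id$.
\end{lem}

\begin{proof}
Enlarging $A$, we may assume that $h$ is based. Call an endpoint $\xi$ \emph{good} if $h$ is the identity near $\xi$ in $Z_\xi$. Call a leaf \emph{fixed} if $h$ fixes both of its endpoints, and \emph{stable} if all leaves in some neighborhood of it are fixed. We make two observations.

(a) \emph{A leaf $\ell$ with a good endpoint $\xi$ is stable.} Every leaf close to $\ell$ has an endpoint in $Z_\xi$ close to $\xi$, and $h$ fixes this endpoint. At most two leaves end there, and $h$ cannot exchange them because it preserves the order.

(b) \emph{If $\ell$ is a limit of fixed leaves different from $\ell$, then both endpoints of $\ell$ are good.} By (L2), each endpoint $\xi$ of $\ell$ is a limit of fixed points in $Z_\xi\setminus\{\xi\}$. So $\xi$ is fixed, and Lemma~\ref{lem:two} applies.

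The set of stable leaves is open by definition, closed by (b) and (a), and non-empty by (a). No leaf is isolated, so by (b) the endpoints of a stable leaf are good. By (a), a leaf that shares an endpoint with a stable leaf is then stable. Hence if one leaf on the boundary of a gap is stable, all of them are.

Let $W$ be the union of the stable leaves and of the gaps adjacent to them. A point close to a leaf $\ell$ lies either on a leaf close to $\ell$ or in a gap with a side close to $\ell$. So $W$ is open and closed in $\wt S$, and $W=\wt S$. Thus every leaf is fixed. The endpoints of leaves are dense in $L$, so $h=\id$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}
We begin with the finiteness statement. After enlarging $A$, every $A$-map becomes based when composed with a suitable element of $\Gamma'=\pi_1(S')$. So suppose that there are infinitely many distinct based $A$-maps $h_n$. Passing to a subsequence, we may assume that $h_n$ and $h_n^{-1}$ converge uniformly. Then $k_n=h_n^{-1}h_{n+1}\ne\id$ are based $A_1$-maps of $L$ for some fixed $A_1$, and they converge uniformly to the identity. By Lemma~\ref{lem:order}, they preserve the order for large $n$.

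To a spike $\xi$ associate the triple formed by $\xi$ and the other endpoints of the two leaves that end at $\xi$. These triples form finitely many $\Gamma$-orbits, and $\Gamma$ acts properly on triples of distinct points. So they form a discrete set, which each $k_n$ permutes. Therefore any given spike is fixed by $k_n$ for all large $n$.

Fix a spike $\xi$, and let $r$ be given by Lemma~\ref{lem:two} for $A_1$ and $\xi$. By (L1), a leaf ending at $\xi$ is a limit of other leaves that are sides of gaps. So there is a spike $x\in Z_\xi$ with $0<|x-\xi|<r$. For large $n$, the map $k_n$ fixes $\xi$ and $x$. Lemmas~\ref{lem:two} and~\ref{lem:cont} give $k_n=\id$, a contradiction.

The group $\Gamma$ acts by precomposition on the finite set of $\Gamma'$-orbits of $A$-maps. The stabilizer of the orbit of $h$ is
\begin{equation}\label{eq:Gh}
\Gamma_h=\{\gamma\in\Gamma:\ h\gamma h^{-1}\in\Gamma'\},
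\end{equation}
which therefore has finite index in $\Gamma$. The same argument for $h^{-1}$ shows that $h\Gamma_hh^{-1}$ has finite index in $\Gamma'$. Conjugation by $h$ preserves peripheral elements, by Lemma~\ref{lem:order}. So it is induced by a homeomorphism $\wt S/\Gamma_h\to\wt S'/h\Gamma_hh^{-1}$. The corresponding lift is a quasi-isometry, and its boundary map is $h$ by equivariance. This proves the theorem. \qed

\section{From quasisymmetries to end invariants}\label{sec:only}

In this section $f:\La\to\La'$ is a quasisymmetry, and the two limit sets are neither Jordan curves nor $\cbar$. Let $F:C\to C'$ be a quasi-isometry with boundary map $f$, and let $\bar F$ be a coarse inverse. The targets are convex, so averaging with a partition of unity lets us assume that $F$ and $\bar F$ are Lipschitz.

\subsection{Invariance of the compact core}
Weak tangents are used in \cite[\S 4.1]{HL26} to detect the rank of a cusp. Here they detect the whole of $Y$. Fix a point $o\in\Hyp^3$.

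\begin{lem}\label{lem:tangent}
Let $x_n\in C$ satisfy $d(x_n,Y)\to\infty$. Let $\alpha_n$ be isometries of $\Hyp^3$ with $\alpha_n(x_n)=o$, such that $\alpha_n(\La)$ has a Hausdorff limit $\La_\infty$. Then $\La_\infty$ is not homeomorphic to $\La'$.
\end{lem}

\begin{proof}
If the distance from $x_n$ to $\Hyp^3\setminus C$ is unbounded, then $\La_\infty=\cbar$, and we are done. Otherwise $x_n$ stays at bounded distance from the frontier of $C$, so it goes arbitrarily high into rank-one cusps. After conjugation by $\alpha_n$, the corresponding parabolic groups subconverge to a one-parameter parabolic group. This group preserves $\La_\infty$, and its fixed point belongs to $\La_\infty$. In suitable coordinates, then,
\[
\La_\infty=(\R\times Z)\cup\{\infty\}
\]
for a closed set $Z\subset\R$.

If $Z$ is empty or a point, $\La_\infty$ is a point or a circle. If $Z$ is a non-degenerate interval, $\La_\infty$ has interior, whereas $\La'$ has none; we conclude by invariance of domain. If $Z$ is disconnected, then $\infty$ is the only cut point of $\La_\infty$, whereas no point of $\La'$ is fixed by $G'$.
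\end{proof}

\begin{prop}\label{prop:core}
The set $F(Y)$ is at finite Hausdorff distance from $Y'$.
\end{prop}

\begin{proof}
Suppose that $d(x_n,Y)\to\infty$ while $d(F(x_n),Y')$ stays bounded. Choose isometries $\alpha_n$ with $\alpha_n(x_n)=o$, and $g_n\in G'$ such that $g_nF(x_n)$ stays bounded. The maps $g_nF\alpha_n^{-1}:\alpha_n(C)\to C'$ are uniform quasi-isometries that move $o$ a bounded distance. So their boundary maps are uniformly bi-H\"older. A subsequence converges to a homeomorphism $\La_\infty\to\La'$, contradicting Lemma~\ref{lem:tangent}. Hence $\bar F(Y')$ lies in a bounded neighborhood of $Y$. Exchanging the roles of the two groups completes the proof.
\end{proof}

The inclusions $Y\subset C$ and $Y'\subset C'$ are uniformly proper. So $F|_Y$ is at bounded distance from a quasi-isometry $\varphi:Y\to Y'$, which extends continuously to $f$. It remains to show that $\varphi$ preserves the end invariants.

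\subsection{Lifting to the deep components}
A deep component need not be simply connected, and the laminations live in its universal cover. The next statement lets us pass to that cover.

\begin{prop}\label{prop:lift}
There is a bijection $D\mapsto D'$ between the deep components such that the following hold, with uniform constants.
\begin{enumerate}
\item $F|_D$ is at bounded distance from a homotopy equivalence $D\to D'$ that lifts to a quasi-isometry $\wt F:\wt D\to\wt D'$.
\item $F|_{\Sigma_D}$ is at bounded distance from a homotopy equivalence $\Sigma_D\to\Sigma_{D'}$ that lifts to a quasi-isometry $\Phi:\wt\Sigma\to\wt\Sigma'$ at bounded distance from $\wt F|_{\wt\Sigma}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho=d(\cdot,Y)$ and $\rho'=d(\cdot,Y')$. By Proposition~\ref{prop:core}, the functions $\rho'\circ F$ and $\rho$ are comparable up to multiplicative and additive constants. Let $D^t\subset D$ be the preimage of $\Sigma\times[t,\infty)$. It is connected. Since $\rho$ descends to a proper function on $C/G$, the families $D^t$ and $\{x\in D:\rho(x)\ge t\}$ are cofinal in each other. Pushing along the product structure gives a Lipschitz retraction $r_t:D\to D^t$, homotopic to the identity through tracks of bounded length. There are finitely many orbits of deep components, so all the choices below can be made uniformly.

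Choose $s$ so that $F(D^s)$ misses $Y'$ and $\bar F(D'^s)$ misses $Y$, for all deep components. By connectedness, $F(D^s)$ lies in a single deep component $D'$. Choose $t\ge s$ so that $F(D^t)\subset D'^s$ and so that, for $x\in D^t$, the geodesic from $x$ to $\bar FF(x)$ stays in $D$. Then $\bar F(D'^s)\subset D$. By symmetry, $D\mapsto D'$ is a bijection.

Consider the Lipschitz maps $Fr_s:D\to D'$ and $\bar Fr_s':D'\to D$. We have
\[
\bar Fr_s'Fr_s\ \simeq\ \bar Fr_s'Fr_t\ =\ \bar FFr_t\ \simeq\ r_t\ \simeq\ \id,
\]
and each homotopy has tracks of bounded length in $D$. The same holds for the other composition. So the two maps are homotopy equivalences, and suitable lifts are Lipschitz and coarsely inverse to each other. This proves (1).

The distance from a point of $\wt D$ to $\wt\Sigma$ is the value of $\rho$ at its projection. So $\wt F(\wt\Sigma)$ is at bounded Hausdorff distance from $\wt\Sigma'$. Compose $Fr_s|_{\Sigma_D}$ with the product retraction $D'\to\Sigma_{D'}$. Since $\wt\Sigma\subset\wt D$ and $\wt\Sigma'\subset\wt D'$ are uniformly proper, the lift of this composition is a quasi-isometry. This proves (2).
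\end{proof}

The component $D$ is a single cone exactly when it accumulates at only one point of $\La$. So cones correspond to cones, and Proposition~\ref{prop:lift}\,(2) gives (E1) for their faces. From now on, $\Sigma$ and $\Sigma'$ are decorated surfaces.

\subsection{Recovering the faces and the laminations}

\begin{lem}\label{lem:fibers}
The boundary map $h:\pinf\wt\Sigma\to\pinf\wt\Sigma'$ of $\Phi$ induces a bijection between the fibers listed in Theorem~\ref{thm:ct}.
\end{lem}

\begin{proof}
Let $Q$ be a model group for $\Sigma$, and choose an equivariant quasi-isometry from $\wt\Sigma$ to the universal cover of the compact core of $Q$. It matches the faces. Theorem~\ref{thm:elt}\,(2) extends it equivariantly over the degenerate ends, and Lemma~\ref{lem:glue} gives a quasi-isometry $\wt D\to C(Q)$. The same applies to $\Sigma'$, with a model group $Q'$.

Thus $\wt F$ becomes a quasi-isometry $C(Q)\to C(Q')$. Let $u$ be its boundary map, a homeomorphism. Since $\Phi$ is at bounded distance from $\wt F|_{\wt\Sigma}$, continuity of the Cannon--Thurston extensions gives $c'\circ h=u\circ c$.
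\end{proof}

Call a geodesic of $\wt\Sigma$ a \emph{chord} if its endpoints lie in one fiber. We claim that the leaves are exactly the chords that are limits of chords of other fibers. A leaf is not isolated, and the leaves of one fiber form a locally finite family, so every leaf is such a limit. Conversely, a chord that is not a leaf lies in the interior, relative to $\wt\Sigma$, of the convex hull of its fiber. The hulls of distinct fibers are disjoint, so this chord is not such a limit. The claim and Lemma~\ref{lem:fibers} show that $h$ matches the leaves.

The infinite fibers are those of type (iii). The accumulation points of such a fiber are the two endpoints of its axis, so $h$ matches the axes. An axis is a boundary line of $\wt\Sigma$ if the leaves of its fiber form one chain, and is an interior axis if they form two. So $h$ matches the boundary lines. By Lemma~\ref{lem:order}, it preserves or reverses the cyclic order.

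It follows that $h$ sends the ideal boundary of each region $\wt T$ cut out by the axes onto that of such a region $\wt T'$. By the Morse lemma, $\Phi$ sends axes and regions to within uniformly bounded Hausdorff distance of the corresponding axes and regions.

Finally, $\Phi$ is equivariant for an isomorphism $\pi_1(\Sigma_D)\to\pi_1(\Sigma_{D'})$ of deck groups. So these correspondences descend to bijections between the faces in $\Sigma_D$ and those in $\Sigma_{D'}$, and (E1) holds. The isomorphism carries $\pi_1(T)$, the stabilizer of $\wt T$, onto $\pi_1(T')$. Composing $\Phi|_{\wt T}$ with the nearest point projection to the convex set $\wt T'$ gives a continuous equivariant quasi-isometry, with uniform constants, that matches the laminations. This is (E2). We have proved the following.

\begin{prop}\label{prop:only}
The quasi-isometry $\varphi$ preserves the end invariants. \qed
\end{prop}

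\section{From end invariants to quasisymmetries}\label{sec:if}

In this section $G$ and $G'$ are arbitrary, and $\varphi:Y\to Y'$ preserves the end invariants with constant $A$.

\begin{prop}\label{prop:ends}
For each degenerate face $T$ there is a quasi-isometry $\Psi_T:U_T\to U_{T'}$ that is equivariant for an isomorphism between finite index subgroups of $H_T$ and $H_{T'}$. These maps can be chosen to satisfy the hypotheses of Lemma~\ref{lem:glue}. The ending laminations of $T$ and $T'$ are commensurable.
\end{prop}

\begin{proof}
Let $T$ and $T'$ cover the surfaces $S$ and $S'$, with fundamental groups $\Gamma$ and $\Gamma'$. The deck group $\Delta=\pi_1(T)$ is normal in $\Gamma$, and $H_T=\Gamma/\Delta$. Let $\Phi_T:\wt T\to\wt T'$ be the lift given by (E2), and let $h$ be its boundary map.

By Theorem~\ref{thm:D}, the group $\Gamma_h$ of \eqref{eq:Gh} has finite index in $\Gamma$. Moreover, $h$ is induced by a homeomorphism between the finite covers corresponding to $\Gamma_h$ and $h\Gamma_hh^{-1}$, and this homeomorphism matches the laminations. So the laminations are commensurable.

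Since $\Phi_T$ lifts a homotopy equivalence, $h\Delta h^{-1}=\Delta'$. In particular $\Delta\subset\Gamma_h$, and $H_h=\Gamma_h/\Delta$ is a finite index subgroup of $H_T$. The quotient $U_T/H_h$ is a neighborhood of a degenerate end of $\Hyp^3/H_h$. Its surface is $\wt T/\Gamma_h$, and its ending lamination is the lifted one. The same holds on the side of $G'$.

Theorem~\ref{thm:elt}\,(2) now gives a $\Gamma_h$-equivariant quasi-isometry $\wt U_T\to\wt U_{T'}$ that matches the half-planes and has an equivariant coarse inverse. Being $\Delta$-equivariant, it descends to an $H_h$-equivariant quasi-isometry $\Psi_T:U_T\to U_{T'}$. On $\wt T$ it is at bounded distance from a quasi-isometry $\wt T\to\wt T'$ with boundary map $h$. By \S\,\ref{ss:hull}, the distance between $\Psi_T$ and $\varphi$ on $T$ is therefore bounded in terms of $A$ and the map $\Psi_T$ alone.

It remains to make the constants uniform. There are finitely many $G$-orbits of faces $T$ and finitely many $G'$-orbits of faces $T'$. Translate $T$ and $T'$ to fixed representatives. By the finiteness in Theorem~\ref{thm:D}, only finitely many maps $h$ then occur, up to post-composition with $\Gamma'$. We carry out the construction once for each of them, and obtain all other $\Psi_T$ by composing with elements of $G$ and $G'$.
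\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:ends} and Lemma~\ref{lem:glue}, the map $\varphi$ extends to a quasi-isometry $C\to C'$. Its boundary map is quasisymmetric, which proves (1). The existence in (2) is Proposition~\ref{prop:only}. If two quasi-isometries that preserve the end invariants induce the same map of limit sets, then their extensions to $C$ are at bounded distance. As $Y'$ is uniformly proper in $C'$, so are the two quasi-isometries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\varphi$ be given by Theorem~\ref{thm:A}\,(2), and apply Proposition~\ref{prop:ends}. This gives (1). Let $\theta$ be the isomorphism, defined on $H_h$, for which $\Psi_T$ is equivariant. Each $\xi\in\La(H_T)$ is a limit of points $y_n\in T$, and $\Psi_T$ is at bounded distance from $\varphi$ on $T$. Hence, for $g\in H_h$,
\[
f(g\xi)=\lim\Psi_T(gy_n)=\lim\theta(g)\Psi_T(y_n)=\theta(g)f(\xi).
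\]
Since $\varphi(T)$ is at finite Hausdorff distance from $T'$, we also have $f(\La(H_T))=\La(H_{T'})$.
\end{proof}

\section{Classification and rigidity}\label{sec:app}

\subsection{Singly degenerate groups}

\begin{proof}[Proof of Corollary~\ref{cor:single}]
Let $f:\La(G)\to\La(G')$ be quasisymmetric. The space $Y$ has a single degenerate face $T$. It is simply connected, and every parabolic face contains one of its boundary lines. By Theorem~\ref{thm:A}\,(2), the same is true of $Y'$. So $G'=H_{T'}$ is a surface group with one degenerate end and no accidental parabolics; that is, it is singly degenerate.

By Theorem~\ref{thm:B} and its proof, $f$ is equivariant for an isomorphism between finite index subgroups, induced by a surface homeomorphism that matches the ending laminations. Theorem~\ref{thm:elt}\,(1) realizes this isomorphism by a quasiconformal map. That map agrees with $f$ on the attracting fixed points of loxodromic elements, hence on $\La(G)$.

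Conversely, if the laminations are commensurable, Theorem~\ref{thm:elt}\,(1) gives a quasiconformal conjugacy between finite index subgroups. It restricts to a quasisymmetry of the limit sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dendrite}]
There are continuum many ending laminations on $S$ whose gaps are all triangles; almost every measured lamination has such a support. By Theorem~\ref{thm:real}, each is the ending lamination of a singly degenerate group. A commensurability class contains only countably many laminations on $S$, since there are countably many finite covers and countably many isotopy classes of homeomorphisms between them. By Corollary~\ref{cor:single}, we obtain continuum many quasisymmetry classes.

By Theorem~\ref{thm:ct}, each of these limit sets is a locally connected continuum. It has empty interior and connected complement, so it is a dendrite. Removing the image of a fiber with $n$ points leaves $n$ components. Hence the branch points are the images of the gaps, and all have order three. Any two cut points come from disjoint leaves or gaps, which by (L1) are separated by a further gap. So the branch points are dense in every arc. These properties characterize a single dendrite up to homeomorphism, the Wa\.zewski dendrite of order three \cite{CD94}.
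\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
It is clear that (2) implies (3).

\subsection*{Relatively acylindrical groups are rigid}
Assume (1). By Corollary~\ref{cor:single}, we may assume that $G$ is not singly degenerate. We first deform $\La(G)$ to a Schottky set, that is, to the complement of at least three disjoint open round disks.

Let $(\widehat K,\widehat P)$ be the double of $(K,P)$ along $R$. By relative acylindricity and the usual cut-and-paste argument, it is a pared manifold, and $\pi_1(K)$ injects into $\pi_1(\widehat K)$. The components of $\partial\widehat K\setminus\widehat P$ are two copies of each $S_i$, to which we assign the ending lamination of $S_i$. The same curves on $S_i$ bound disks in $K$ and in $\widehat K$, so the Masur domain condition holds. If $(\widehat K,\widehat P)$ were an $I$-bundle, then $R$ would be horizontal in it and $G$ would be singly degenerate.

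Theorem~\ref{thm:real} therefore gives a Kleinian group with these end invariants, and its limit set is $\cbar$. (For $k=0$ this is Thurston's hyperbolization theorem.) By Theorem~\ref{thm:elt}\,(1), the reflection of $\widehat K$ in $R$ is homotopic to an orientation-reversing isometry. For each component $R_j$ of $R$, some lift of this isometry commutes with $\pi_1(R_j)$, so it fixes the limit set of $\pi_1(R_j)$ pointwise. The lift is thus a reflection. As the boundary curves of $R_j$ are parabolic, the limit set of $\pi_1(R_j)$ is a round circle.

Consider the subgroup $G_0=\pi_1(K)$. It has core $(K,P)$, and the degenerate ends adjacent to $K$ lift to its quotient manifold. Its other ends face the Fuchsian subgroups $\pi_1(R_j)$, so they are geometrically finite. By Theorem~\ref{thm:elt}\,(1), the groups $G$ and $G_0$ are quasiconformally conjugate, and we may assume that $G=G_0$. Every component of $\Omega(G)$ is now a round disk. Since $\La=\La(G)$ is not a circle, it is a Schottky set. It has measure zero by tameness and \cite{Can93}.

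By \cite[Theorem 1.1]{BKM09}, every quasisymmetry between Schottky sets of measure zero is the restriction of a M\"obius map. So the group $\mathcal G$ of quasisymmetries of $\La$ is the stabilizer of $\La$ in the M\"obius group. This stabilizer is closed, contains the Zariski dense subgroup $G$, and is not transitive on $\cbar$. It is therefore discrete.

Let $G_1<\mathcal G$ be finitely generated with limit set $\La$. By Ahlfors' finiteness theorem, the quotient of the frontier of $C$ by $G_1$ has finite area. The quotient by $\mathcal G$ has positive area, so $G_1$ has finite index in $\mathcal G$. This applies to $G$. It also applies to $f^{-1}G'f$ for any quasisymmetry $f:\La\to\La(G')$, because this group acts minimally on $\La$. Hence $G\cap f^{-1}G'f$ has finite index in both groups, which proves (2).

\subsection*{Disks and annuli give flexibility}
We first note that a virtually equivariant self-map $f$ of $\La$ which is the identity on a non-empty open set $O\subset\La$ is the identity. Choose a loxodromic element $g$ of the relevant finite index subgroup with attracting fixed point in $O$. The M\"obius maps $g$ and $fgf^{-1}$ agree on $\La$ near this point, so they are equal. Then $f$ is the identity on $\bigcup_ng^{-n}(O)$, which is dense in $\La$.

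Suppose that (1) fails. It is enough to find a quasiconformal map that preserves $\La$ and is the identity on a non-empty open subset of $\La$, but not on all of $\La$. We use the two constructions of \cite[\S 5.1]{HL26}.

Assume first that $R$ is compressible. Then some component $\Omega_0$ of $\Omega(G)$ contains a smooth Jordan curve whose two sides $W$ and $W^*$ both meet $\La$. Choose a loxodromic element $g$ that stabilizes $\Omega_0$ and has both fixed points in $W^*$. Replacing $g$ by a power, we may assume that $W$ and $g(W)$ have disjoint closures. Join them by an arc in $\Omega_0$, and thicken the union slightly to a Jordan domain that contains no further limit points. Some diffeomorphism supported in this domain equals $g$ on $W$ and $g^{-1}$ on $g(W)$. It preserves $\La$ and is the identity near the fixed points of $g$.

Assume now that $R$ is incompressible, so that the components of $\Omega(G)$ are simply connected, and that there is an annulus violating (1). Let $g\in G$ represent its core curve.
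\begin{itemize}
\item If $g$ is loxodromic, it preserves two distinct components of $\Omega(G)$. Let $J$ be the union of its two axes in these components, for the Poincar\'e metric, and of its fixed points. Each side of $J$ meets both components, so it meets $\La$.
\item If $g$ is parabolic, then one boundary curve of the annulus is non-peripheral in $R$, because $(K,P)$ is pared. So $g$ has an axis in some component $\Omega_0$. Let $J$ be the union of this axis and the fixed point. The quotient of each side of $J$ by $\langle g\rangle$ is a punctured disk, while $\Omega_0/\langle g\rangle$ has finite modulus. So each side meets $\La$.
\end{itemize}
In both cases $J$ is a Jordan curve. Let $W$ be one of its sides. Define a map to be $g$ on $W$, and the identity outside the union of $W$ and thin $\langle g\rangle$-invariant collars of the axes in $\Omega(G)$. On each collar, interpolate by a lift of a Dehn twist of the compact quotient annulus. The result is a homeomorphism of $\cbar$ that is quasiconformal away from the fixed points of $g$, hence quasiconformal. It preserves $\La$, equals $g$ on $\La\cap W$, and is the identity on the rest of $\La$.

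So (3) fails, and the proof is complete. \qed

\end{document}
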